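\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathbb O}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\mathbf G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Ffour}{\mathrm F_{4(-20)}}
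\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\title[Expansion in all finite quotients]{Expansion in All Finite Quotients of Quaternionic Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every lattice in $\Sp(n,1)$, $n\geq 4$, or in $\Ffour$ has a finitely generated subgroup of infinite index which maps onto each finite quotient of the lattice, congruence or not, and whose generators turn these quotients into a family of expanders. The spectral gap is uniform over all finite-dimensional unitary representations. In higher rank, expansion in all finite quotients is obtained from the congruence subgroup property. Here we use instead the Galois action on the \'etale fundamental group of a unitary Shimura surface, based at a CM point. It follows that the non-uniform lattices in these groups do not have property FD of Lubotzky and Shalom.
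\end{abstract}
\maketitle

\section{Introduction}

Let $m\geq 3$ and let $S$ be a finite subset of $\SL_m(\ZZ)$. The group $H=\langle S\rangle$ is called \emph{thin} if it is Zariski dense and has infinite index. The theory of super-approximation shows that the reduction maps
$$
H\longrightarrow \SL_m(\ZZ/q\ZZ),\qquad q\geq 1,
$$
hardly distinguish a thin group from a lattice. Their images have bounded index, and by a theorem of Bourgain--Varj\'u \cite{BV12} the Cayley graphs of these images with respect to $S$ are expanders. Applied to the profinitely dense free groups of \cite{SoV00}, this gives the following statement (compare \cite[Lemma 3.2]{BB20}).

\begin{thm}[Soifer--Venkataramana, Bourgain--Varj\'u]\label{classical}
For $m\geq 3$ there is a finite set $S\subset \SL_m(\ZZ)$ with the following properties.

(a) The group $\langle S\rangle$ is thin and maps onto every finite quotient of $\SL_m(\ZZ)$.

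(b) The Cayley graphs of all these quotients with respect to $S$ form a family of expanders.
\end{thm}

Super-approximation is a statement about congruence quotients. It is the congruence subgroup property of $\SL_m(\ZZ)$ that allows Theorem \ref{classical} to speak of \emph{all} finite quotients, and this is what several applications need. Bowen--Burton \cite{BB20} use such a subgroup to relate flexible stability to soficity. Earlier, Bekka \cite{Be99} combined the congruence subgroup property with a spectral gap for a subgroup of infinite index, to show that finite-dimensional representations are not dense in the unitary dual of $\SL_m(\ZZ)$.

In rank one this route is not available. For cocompact lattices in $\SL_2(\RR)$ and $\SL_2(\CC)$ even part (a) is false, because finitely generated subgroups are separable \cite{Sc78,Ag13}. The lattices in $\Sp(n,1)$, $n\geq 2$, and $\Ffour$ share property (T) and superrigidity with $\SL_m(\ZZ)$, but describing their finite quotients is a long-standing problem; see \cite[\S4]{Lu05} and \cite[Remark 1.4]{McS26}. In this paper we prove the analogue of Theorem \ref{classical} for all of these lattices, apart from those in $\Sp(2,1)$ and $\Sp(3,1)$, without knowing what their finite quotients are.

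\subsection{Main results.}
Let $\cG$ be one of the Lie groups $\Sp(n,1)$ with $n\geq 4$, or $\Ffour$. Let $\Gamma$ be any lattice in $\cG$, uniform or not. In a unitary representation of $\Gamma$, we write $P_\Gamma$ for the orthogonal projection onto the invariant vectors.

\begin{thm*}[Theorem \ref{mainthm}]
There are a finite set $S\subset\Gamma$ and a constant $\varepsilon>0$ with the following properties.

(a) The group $H=\langle S\rangle$ is Zariski dense and has infinite index in $\Gamma$. It is the free product of a non-trivial free group and three lattices in $\Sp(2,1)$.

(b) For every finite-dimensional unitary representation $\pi$ of $\Gamma$ and every vector $v$,
$$
\sum_{s\in S}\|\pi(s)v-v\|^2\geq \varepsilon\,\|v-P_\Gamma v\|^2 .
$$

(c) The group $H$ is transitive on every finite transitive $\Gamma$-set $Y$, and
$$
\sum_{s\in S}|sZ\,\triangle\, Z|\geq \frac{\varepsilon}{2}\,|Z|\qquad\text{for all } Z\subset Y \text{ with } |Z|\leq |Y|/2 .
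$$
In particular $H$ maps onto every finite quotient of $\Gamma$, and the Cayley graphs of these quotients with respect to $S$ form a family of expanders.
\end{thm*}

Part (b) includes the representations with infinite image. By the Peter--Weyl theorem, it says that $H$ acts with a spectral gap on every compact group in which $\Gamma$ has dense image, and that the gap does not depend on the compact group.

The proof rests on one relation in the profinite completion $\widehat\Gamma$. The lattice $\Gamma$ contains the fundamental group of a unitary Shimura surface. In it we find elements $a$, $b$ and $c=aba$ which come from three Shimura curves through a common CM point. An element of the Galois group fixing this point induces an automorphism of the \'etale fundamental group of the surface, and this automorphism preserves the subgroups given by the curves. Applying it to the identity $c=aba$, we obtain
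\begin{equation}\label{introrelation}
c\in \overline{A_1}\;\overline{A_2}\;\overline{A_1}\;\overline{A_3}\qquad\text{in }\widehat\Gamma .
\end{equation}
Here the $A_i$ are lattices in three copies of $\Sp(2,1)$, and Shimura's reciprocity law lets us choose them to avoid any prescribed finite set of non-trivial elements. This makes it possible to place them in a free product $H$ with $\langle H,c\rangle=\Gamma$. As the $A_i$ have property (T), the relation \eqref{introrelation} forces $c$ to almost fix every vector which is almost fixed by $S$.

\subsection{An application to the unitary dual.}
A group has \emph{property FD} if its unitary representations with finite image are dense in its unitary dual. Lubotzky and Shalom \cite[Question 6.5]{LS04} asked whether an infinite group with property (T) can have property FD. The uniform lattices in $\cG$ are easily excluded: they have irreducible finite-dimensional unitary representations with infinite image, and these are isolated by property (T). That argument does not apply to non-uniform lattices, whose finite-dimensional unitary representations all have finite image.

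\begin{cor*}[Corollary \ref{lastcor}]
The representation $\ell^2(\Gamma/H)$ is not weakly contained in the family of finite-dimensional unitary representations of $\Gamma$. In particular, no non-uniform lattice in $\cG$ has property FD.
\end{cor*}

\subsection{Relation to earlier work.}
Expansion of thin subgroups of $\Gamma$ in congruence quotients follows from work of Salehi Golsefidy--Varj\'u \cite{SV12} and He--de Saxc\'e \cite{HS21}. Those theorems apply to every thin subgroup, while ours produces a particular one, but they give no information on non-congruence quotients. We know of no earlier example of an infinite index subgroup of a rank one lattice that expands in all finite quotients. A negative answer to the question of Lubotzky and Shalom for all infinite Kazhdan groups is claimed in the preprint \cite{Q25}, although the later paper \cite{FW26} still lists the question as open. We have not checked that claim and do not use it.

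Several of our tools have precedents. Galois conjugation of Shimura varieties was used by Milne--Suh \cite{MS10} and Stover \cite{St19} to find different lattices with the same profinite completion. Constructing profinitely dense subgroups by ping-pong goes back to Margulis--Soifer \cite{MSo81}. The passage from a failure of separability to a proper dense subgroup is related to the work of Long \cite{Lo88} on engulfing. Deducing almost invariance from a product of boundedly many subgroups is the method of Shalom \cite{Sh99}, and the corollary follows from the theorem by the reasoning of \cite{Be99}.

By \cite{AGM09} and \cite{Min06}, the relation \eqref{introrelation} with $c\notin H$ would be impossible in a uniform lattice if all hyperbolic groups were residually finite. A hyperbolic group which is not residually finite was recently constructed, by a different method, in \cite{OAI26}. Our proof is independent of that construction.

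\section{Background on quaternionic and octonionic lattices}\label{Section2}

In this section, we put the arithmetic structure of $\Gamma$ in a normal form and construct a family of subgroups of $\cG$ isomorphic to $\Sp(2,1)$.

\subsection{Notation.}
The group $\cG$ and the lattice $\Gamma$ are fixed throughout. We let $X$ be the symmetric space of $\cG$ and $\partial X$ its boundary sphere. The profinite completion of a group $\Delta$ is written $\widehat\Delta$.

Lattices in $\cG$ and in $\Sp(2,1)$ have property (T) \cite[Theorem 1.7.1 and \S3.3]{BHV08}. In particular they are finitely generated and have finite abelianization. If $\Delta$ has property (T) and $R$ is a finite generating set, then there is a constant $C\geq 1$ such that
\begin{equation}\label{kazhdan}
\|v-P_\Delta v\|\leq C\max_{s\in R}\|\pi(s)v-v\|
\end{equation}
for every unitary representation $\pi$ of $\Delta$ and every vector $v$.

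\subsection{The arithmetic structure of $\Gamma$}\label{arith}
By the theorems of Corlette \cite{Co92} and Gromov--Schoen \cite{GS92}, the lattice $\Gamma$ is arithmetic. Thus there are a totally real field $F\subset\RR$ and a simply connected absolutely almost simple $F$-group $G$, compact at all other real places of $F$, such that $G(\RR)=\cG$ and $\Gamma$ is commensurable with $G(\cO_F)$. We fix a torsion-free subgroup $\Gamma_0$ of finite index in $\Gamma\cap G(\cO_F)$.

Choose a non-square $d\in\cO_F$ which is positive for the given embedding $F\subset\RR$ and negative for all the others. The group $G$ can be described as follows.

\begin{itemize}
\item If $\cG=\Sp(n,1)$, then $G$ is the unitary group of a hermitian form on $D^{n+1}$, where $D$ is a totally definite quaternion algebra over $F$. Such forms are classified by their ranks and their signatures at the real places \cite[Chapter 10, \S1]{Sch85}. After scaling, we may therefore assume that the form is $\langle -d,1,\dots,1\rangle$ in a basis $e_0,\dots,e_n$.

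\item If $\cG=\Ffour$, then $G$ is determined by its real localizations, by the Hasse principle \cite[Theorem 6.6]{PR94}. Hence we may assume that $G=\Aut(J)$, where $J$ is the Jordan algebra of $3\times 3$ matrices over the Cayley algebra $\OO=(-1,-1,-1)_F$ which are self-adjoint for the form $\langle -d,1,1\rangle$. Rows and columns are numbered $0,1,2$. In this case we put $D=(-1,-1)_F\subset\OO$.
\end{itemize}

In both cases we choose a maximal subfield $E$ of $D$. It is a CM extension of $F$, and we fix an embedding $E\subset\CC$ extending $F\subset\RR$. Let $V=E^3$, with basis $e_0,e_1,e_2$ and hermitian form $\langle -d,1,1\rangle$. For a non-zero vector $y\in Fe_1+Fe_2$, put
$$
V_y=Ee_0+Ey .
$$
We regard $\mathrm U(V_y)$ and $\SU(V_y)$ as subgroups of $\mathrm U(V)$ acting trivially on $V_y^\perp$.

\subsection{The subgroups $G_y$}

\begin{prop}\label{subgroups}
There is an embedding of $F$-groups $\SU(V)\subset G$, and for each non-zero $y\in Fe_1+Fe_2$ there is a simply connected $F$-subgroup $G_y\subset G$ of type $\mathrm C_3$, with the following properties.

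(a) We have $\SU(V_y)\subset G_y$ and $G_y(\RR)\cong\Sp(2,1)$.

(b) The group $G_y(\RR)$ preserves a totally geodesic subspace $X_y\subset X$, and $\partial X_y\cap\partial X_{y'}=\emptyset$ whenever $y$ and $y'$ are not proportional.
\end{prop}

\begin{proof}
The subspaces $X_y$ will all pass through one point $o$. A common boundary point of $X_y$ and $X_{y'}$ would give a common geodesic ray from $o$. For (b) it is therefore enough to check that their tangent spaces at $o$ meet trivially.

Suppose first that $\cG=\Sp(n,1)$. The inclusion $E\subset D$ embeds $\SU(V)$ in $G$, acting on the span of $e_0,e_1,e_2$. For $y=\xi e_1+\eta e_2$, let $W_y$ be the $D$-span of
$$
e_0,\qquad \xi e_1+\eta e_2,\qquad \xi e_3+\eta e_4 .
$$
Let $G_y$ be the unitary group of $W_y$, acting trivially on $W_y^\perp$, and let $X_y$ be the space of negative lines in $W_y\otimes_F\RR$. Then (a) is clear. If $y$ and $y'$ are not proportional, then $W_y\cap W_{y'}$ is the line $o$ spanned by $e_0$, which gives (b).

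Now suppose that $\cG=\Ffour$. Let $\tau$ be the automorphism of $\OO$ which is $1$ on $D$ and $-1$ on $D^\perp$, acting on $J$ entry by entry. Its fixed subalgebra $J_D$ consists of the matrices with entries in $D$, and has dimension $15$. We use two standard facts \cite[Chapter IX]{Ja68}, \cite[\S2.11]{Yo09}. First, all involutions of $J$ with a fixed subalgebra of dimension $15$ are conjugate over $\overline F$. Second, the centralizer of $\tau$ in $G$ is an almost direct product of simply connected groups of types $\mathrm A_1$ and $\mathrm C_3$, and the factor $G'$ of type $\mathrm C_3$ maps isogenously onto $\Aut(J_D)$. Thus $G'$ is the unitary group of the form $\langle -d,1,1\rangle$ on $D^3$, acting on $J_D$ by conjugation. This gives the embedding $\SU(V)\subset G'\subset G$.

Let $r_y\in\GL_3(F)$ be the matrix which is $-1$ on $V_y$ and $1$ on $V_y^\perp$. Let $R_y\in G(F)$ be conjugation by $r_y$ on $J$. It commutes with $\tau$, so $\iota_y=\tau R_y$ is an involution and $R_y$ normalizes $G'$. For $g\in\SU(V_y)$, the commutator of $R_y$ and $g$ lies in $G'$ and acts trivially on $J_D$. It therefore lies in a finite group, and it is trivial because $\SU(V_y)$ is connected. Hence $\SU(V_y)$ is contained in the centralizer $Z_y$ of $\iota_y$.

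Over $\RR$, a rotation of the plane $\RR e_1+\RR e_2$ conjugates $\iota_y$ to $\iota_{e_1}$. The latter fixes exactly the matrices whose $(0,1)$ entry lies in $D$ and whose $(0,2)$ and $(1,2)$ entries lie in $D^\perp$. These form a subalgebra of dimension $15$. So $Z_y$ is again of type $\mathrm A_1\mathrm C_3$, and we let $G_y$ be its factor of type $\mathrm C_3$.

The space $X$ is the $\cG$-orbit of the idempotent $o=\diag(1,0,0)$. The $(1,0)$ and $(2,0)$ entries identify its tangent space at $o$ with $\RR^2\otimes\OO_\RR$. On this space $\tau$ acts through the second factor, and $R_y$ acts through the reflection of $\RR^2$ that fixes $y$. Let $X_y$ be the fixed set of $\iota_y$ in $X$. It is the symmetric space of $Z_y(\RR)$, and its tangent space at $o$ is
$$
(y\otimes D_\RR)\oplus(y^\perp\otimes D_\RR^\perp),
$$
of dimension $8$. Since $Z_y(\RR)$ has real rank at most one, exactly one of its two factors is non-compact. By the dimension of $X_y$ this is $G_y(\RR)$, which is therefore $\Sp(2,1)$. The almost simple group $\SU(V_y)$ is isotropic over $\RR$, so it maps trivially to the anisotropic group $Z_y/G_y$. This proves (a).

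Finally, if $y$ and $y'$ are not proportional, then $\iota_y\iota_{y'}=R_yR_{y'}$ acts on $\RR^2\otimes\OO_\RR$ through a non-trivial rotation of $\RR^2$. It fixes no non-zero tangent vector, which proves (b).
\end{proof}

We put $\Gamma_y=\Gamma_0\cap G_y(F)$. This is an arithmetic lattice in $G_y(\RR)\cong\Sp(2,1)$, so it and its subgroups of finite index have property (T).

\begin{rem}
Proposition \ref{subgroups} is the only place where $n\geq 4$ is used. In quaternionic hyperbolic space of dimension $2$ or $3$, two quaternionic planes through a point always share a line. We do not know whether the main theorem holds for $n=2$ or $n=3$.
\end{rem}

\subsection{Dynamics on the boundary}\label{dynamics}
We recall three standard facts on isometries of $X$.

\begin{itemize}
\item A loxodromic element $g$ has exactly two fixed points $g^+,g^-\in\partial X$. As $k\to+\infty$, the maps $g^k$ converge to $g^+$ uniformly on compact subsets of $\partial X\setminus\{g^-\}$.
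\item Every non-empty open subset of $\partial X$ contains both fixed points of some loxodromic element of $\Gamma$.
\item A discrete subgroup of $\cG$ acts properly discontinuously on the complement of its limit set in $\partial X$. In particular, $\Gamma_y$ acts properly discontinuously on $\partial X\setminus\partial X_y$.
\end{itemize}

\section{Construction of a profinite relation}\label{Section3}

In this section, we prove the relation \eqref{introrelation}. The main step is to construct an automorphism of the profinite completion of a lattice in $\SU(V)$.

\subsection{The Shimura surface and its curves}
Consider the $\QQ$-groups
$$
\bT=\Res_{F/\QQ}\mathrm U(Ee_0)\ \subset\ \bU_y=\Res_{F/\QQ}\mathrm U(V_y)\ \subset\ \bU=\Res_{F/\QQ}\mathrm U(V).
$$
Let $h\colon\CC^\times\to\bT(\RR)$ send $w$ to $\diag(w/\bar w,1,1)$ at the given real place of $F$, and to $1$ at the other real places. The conjugacy class of $h$ under $\bU(\RR)$ is the complex $2$-ball $B$, and its class under $\bU_y(\RR)$ is a disc $B_y\subset B$. We obtain inclusions of Shimura data of abelian type
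$$
(\bT,\{h\})\subset(\bU_y,B_y)\subset(\bU,B).
$$
For a compact open subgroup $K\subset\bU(\Af)$, write $\Sh_K$ and $\Sh_{K,y}$ for the Shimura varieties with complex points
$$
\bU(\QQ)\backslash B\times\bU(\Af)/K\qquad\text{and}\qquad \bU_y(\QQ)\backslash B_y\times\bU_y(\Af)/(K\cap\bU_y(\Af)).
$$

\begin{thm}[Shimura, Deligne]\label{canonical}
The varieties $\Sh_K$ and $\Sh_{K,y}$ have models over $E$ with the following properties.

(a) The natural maps $\Sh_{K,y}\to\Sh_K$, and $\Sh_{K'}\to\Sh_K$ for $K'\subset K$, are defined over $E$.

(b) The points $[h,g]$ are defined over $\overline\QQ$. For each $t\in\bT(\Af)$ there is $\sigma\in\Gal(\overline\QQ/E)$ such that
$$
\sigma[h,g]=[h,tg]
$$
for all $g$, simultaneously on all the varieties $\Sh_K$ and $\Sh_{K,y}$.
\end{thm}

\begin{proof}
The reflex field of $(\bT,\{h\})$ is $E$, and it contains the reflex fields of the other two data. We take the base change to $E$ of the canonical models; for their existence and functoriality see \cite{De71,De79} or \cite[\S\S12--14]{Mi05}. The reflex norm of $(\bT,\{h\})$ is $x\mapsto x/\bar x$, which maps the finite ideles of $E$ onto $\bT(\Af)$ by Hilbert's Theorem 90. Part (b) is then the reciprocity law which defines canonical models \cite[Definition 12.8]{Mi05}.
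\end{proof}

From now on, $K$ is the group of elements of $\bU(\Af)$ which lie in $\GL_3(\widehat{\cO}_E)$ and are congruent to $1$ modulo $3$. Put $\Lambda_K=\bU(\QQ)\cap K$. This group is torsion-free by Minkowski's lemma. It acts freely on $B$, because the stabilizers in $\bU(\RR)$ are compact. The determinant of an element of $\Lambda_K$ is a root of unity congruent to $1$ modulo $3$, so $\Lambda_K\subset\SU(V)(F)$. Using the embedding of Proposition \ref{subgroups}, we define
$$
\Lambda=\Lambda_K\cap\Gamma_0,\qquad \Lambda_y=\Lambda\cap\bU_y(\QQ).
$$
Then $\Lambda$ has finite index in $\Lambda_K$, and $\Lambda_y\subset\Gamma_y$. We write $\overline{\Lambda}_y$ for the closure of $\Lambda_y$ in $\widehat\Lambda$.

\subsection{An automorphism of $\widehat\Lambda$}
Fix a prime $\fp\nmid 3d$ of $F$ which splits in $E$, and a prime $\fP$ of $E$ above it. This identifies $\mathrm U(V)(F_\fp)$ with $\GL_3(E_\fP)$, and the factor of $K$ at $\fp$ with $\GL_3(\cO_{E,\fP})$. The inclusion of $\Lambda$ in this compact group extends to a continuous homomorphism
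$$
\kappa\colon\widehat\Lambda\longrightarrow \SU(V)(F_\fp)=\SL_3(E_\fP).
$$

\begin{prop}\label{theta}
There are a continuous automorphism $\theta$ of $\widehat\Lambda$ and an element $z\in E_\fP^\times$, transcendental over $\QQ$, with the following properties.

(a) We have $\theta(\overline\Lambda_y)=\overline\Lambda_y$ for every $y$.

(b) We have $\kappa(\theta(g))=t\,\kappa(g)\,t^{-1}$ for every $g\in\widehat\Lambda$, where $t=\diag(z,1,1)$.
\end{prop}

\begin{proof}
We first prove the statement with $\Lambda_K$ in place of $\Lambda$. The group $\cO_{E,\fP}^\times$ is uncountable, so it contains a transcendental element $z$. View $t=\diag(z,1,1)$ as an element of $\bT(\Af)\cap K$ which is trivial away from $\fp$. Choose $\sigma$ for this $t$ as in Theorem \ref{canonical}(b), and let $E'\subset\overline\QQ$ be its fixed field.

Since $t\in K$, the points $p=[h,1]\in\Sh_K$ and $p_y=[h,1]\in\Sh_{K,y}$ are rational over $E'$. The connected components $M$ and $M_y$ containing them are therefore geometrically connected varieties over $E'$. We have a morphism of pointed $E'$-varieties $(M_y,p_y)\to(M,p)$, which on complex points is
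$$
(\Lambda_K\cap\bU_y(\QQ))\backslash B_y\longrightarrow\Lambda_K\backslash B .
$$
By the Riemann existence theorem, $\pi_1^{\text{\'et}}(M_{\overline\QQ},p)=\widehat{\Lambda}_K$, and the image of $\pi_1^{\text{\'et}}(M_{y,\overline\QQ},p_y)$ in this group is the closure of $\Lambda_K\cap\bU_y(\QQ)$.

The rational point $p$ defines a section of the exact sequence
$$
1\longrightarrow\widehat\Lambda_K\longrightarrow\pi_1^{\text{\'et}}(M,p)\longrightarrow\Gal(\overline\QQ/E')\longrightarrow 1 .
$$
Let $\tilde\sigma$ be the image of $\sigma$ under this section, and let $\theta$ be conjugation by $\tilde\sigma$ on $\widehat\Lambda_K$. For every $y$, the section is induced by the one that $p_y$ defines for $M_y$. Hence $\tilde\sigma$ comes from $\pi_1^{\text{\'et}}(M_y,p_y)$, and so it normalizes the image of $\pi_1^{\text{\'et}}(M_{y,\overline\QQ},p_y)$. This proves (a).

Let $K'$ be an open normal subgroup of $K$. The preimage of $M$ in $\Sh_{K'}$ is a finite \'etale cover of $M$ over $E'$, with complex points $\Lambda_K\backslash(B\times K/K')$. Its fibre over $p$ consists of the points $[h,k]$ with $k\in K/K'$. An element of $\widehat\Lambda_K$ acts on this fibre as left multiplication by its image in $K$. The element $\tilde\sigma$ acts through the Galois action on points, which is left multiplication by $t$. It follows that the image of $\theta(g)$ in $K/K'$ is the conjugate by $t$ of the image of $g$. As $K'$ is arbitrary, this proves (b).

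Finally, $\Lambda_K$ is finitely generated, so $\widehat\Lambda_K$ has only finitely many open subgroups of each index. Some power $\theta^k$ with $k\geq1$ therefore preserves the open subgroup $\widehat\Lambda$. It also preserves $\overline\Lambda_y$, which is the intersection of $\widehat\Lambda$ with the closure of $\Lambda_K\cap\bU_y(\QQ)$. We replace $\theta$ by $\theta^k$ and $z$ by $z^k$.
\end{proof}

\subsection{Three elements of $\Lambda$}\label{three}
The field $F(\sqrt d)$ has two real places above the given place of $F$, and a complex place above each of the others. Its unit rank thus exceeds that of $F$ by one, so it has a unit $\alpha+\beta\sqrt d$ of infinite order with $\alpha,\beta\in F$ and $\alpha^2-d\beta^2=1$. Note that $\beta\neq0$ and $\alpha^2>1$. The matrices
$$
a=\begin{pmatrix}\alpha&\beta&0\\ d\beta&\alpha&0\\0&0&1\end{pmatrix},\qquad
b=\begin{pmatrix}\alpha&0&\beta\\0&1&0\\ d\beta&0&\alpha\end{pmatrix}
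$$
belong to $\SU(V)(F)$. After replacing the unit by a power, we may assume that they belong to $\Lambda$. Put
$$
c=aba,\qquad y_1=e_1,\qquad y_2=e_2,\qquad y_3=(\alpha+1)e_1+e_2 .
$$
No two of the $y_i$ are proportional. We abbreviate $V_{y_i}$, $G_{y_i}$, $X_{y_i}$, $\Gamma_{y_i}$, $\Lambda_{y_i}$ to $V_i$, $G_i$, $X_i$, $\Gamma_i$, $\Lambda_i$.

\begin{lem}\label{matrices}
The elements $a$, $b$, $c$ lie in $\Lambda_1$, $\Lambda_2$, $\Lambda_3$ respectively. In the basis $(e_0,y_i)$ of $V_i$, they have matrices of the form
$$
\begin{pmatrix}\lambda_i&\mu_i\\ \nu_i&\lambda_i\end{pmatrix}\qquad\text{with }\lambda_i,\mu_i,\nu_i\in F^\times\text{ and }\lambda_i^2-\mu_i\nu_i=1 .
$$
Moreover, $c$ is a loxodromic element of $\cG$, with both fixed points in $\partial X_3$.
\end{lem}

\begin{proof}
For $a$ and $b$ this is clear. Using $d\beta^2=\alpha^2-1$, we compute
$$
c=\begin{pmatrix}
\alpha^3+\alpha^2-1&\alpha\beta(\alpha+1)&\alpha\beta\\
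d\alpha\beta(\alpha+1)&\alpha^3+\alpha^2-\alpha&\alpha^2-1\\
d\alpha\beta&\alpha^2-1&\alpha
\end{pmatrix}.
$$
This matrix fixes $e_1-(\alpha+1)e_2$, which spans $V_3^\perp$. On $V_3$ it has the stated form, with
$$
\lambda_3=\alpha^3+\alpha^2-1,\qquad \mu_3=\alpha\beta\big((\alpha+1)^2+1\big),\qquad \nu_3=d\alpha\beta .
$$
In particular $\lambda_3^2=1+\mu_3\nu_3>1$. So $c$ is semisimple and generates an unbounded subgroup of $\cG$, which means that it is loxodromic. Its fixed points lie in $\partial X_3$ because it preserves $X_3$.
\end{proof}

With $\theta$ as in Proposition \ref{theta}, define
$$
x_1=\theta(a),\qquad x_2=\theta(b),\qquad x_3=\theta(c)^{-1}c .
$$
Then $x_i\in\overline\Lambda_i$ by Proposition \ref{theta}(a), and the identity $c=aba$ gives
\begin{equation}\label{relation}
c=x_1x_2x_1x_3\qquad\text{in }\widehat\Lambda .
\end{equation}

\begin{lem}\label{generic}
Let $C_i$ be the closed subgroup of $G(F_\fp)$ generated by $\kappa(x_i)$. Then $C_i\cap\Gamma_0=\{1\}$ for $i=1,2,3$.
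\end{lem}

\begin{proof}
The group $C_i$ is contained in $\SU(V_i)(F_\fp)$, which the basis $(e_0,y_i)$ identifies with $\SL_2(E_\fP)$. By Proposition \ref{theta}(b), we have
$$
\kappa(x_i)=\begin{pmatrix}\lambda_i&z\mu_i\\ z^{-1}\nu_i&\lambda_i\end{pmatrix}\qquad\text{for } i=1,2,
$$
and
$$
\kappa(x_3)=\begin{pmatrix}\lambda_3&-z\mu_3\\ -z^{-1}\nu_3&\lambda_3\end{pmatrix}\begin{pmatrix}\lambda_3&\mu_3\\ \nu_3&\lambda_3\end{pmatrix}
=\begin{pmatrix}*&\lambda_3\mu_3(1-z)\\ \lambda_3\nu_3(1-z^{-1})&*\end{pmatrix}.
$$
In each case the two off-diagonal entries are non-zero. Their ratio is $z^2\mu_i/\nu_i$ for $i=1,2$ and $-z\mu_3/\nu_3$ for $i=3$, so it is transcendental.

Let $\gamma\in C_i\cap\Gamma_0$. Then $\gamma\in\SU(V_i)(F)$, so its entries lie in $E$. It commutes with the non-scalar $2\times2$ matrix $\kappa(x_i)$, and hence $\gamma=\xi+\eta\,\kappa(x_i)$ for some scalars $\xi,\eta\in E_\fP$. If $\eta\neq0$, the off-diagonal entries of $\gamma$ have transcendental ratio, which is absurd. So $\gamma=\pm1$ in $\SL_2(E_\fP)$, and $\gamma=1$ because $\Gamma_0$ is torsion-free.
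\end{proof}

\subsection{Proof of the relation}

\begin{thm}\label{product}
Let $\Sigma$ be a finite subset of $\Gamma_0\setminus\{1\}$. There are subgroups $A_i\subset\Gamma_i$ of finite index, for $i=1,2,3$, which are disjoint from $\Sigma$ and satisfy
$$
\varphi(c)\in\varphi(A_1)\,\varphi(A_2)\,\varphi(A_1)\,\varphi(A_3)
$$
for every homomorphism $\varphi$ from $\Gamma_0$ to a finite group.
\end{thm}

\begin{proof}
The closure $\Omega$ of $\Gamma_0$ in $G(F_\fp)$ is a profinite group containing $\kappa(\widehat\Lambda)$. Its closed subgroup $C_i$ is the intersection of the open subgroups that contain it. By Lemma \ref{generic}, some open subgroup $\Omega_i\subset\Omega$ contains $C_i$ and is disjoint from $\Sigma$. We set $A_i=\Gamma_i\cap\Omega_i$.

The restriction of $\varphi$ to $\Lambda$ extends to a continuous homomorphism $\hat\varphi$ on $\widehat\Lambda$. The conditions
$$
\kappa(g)\in\Omega_i,\qquad \hat\varphi(g)=\hat\varphi(x_i)
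$$
define an open neighbourhood of $x_i$ in $\widehat\Lambda$. Since $x_i\in\overline\Lambda_i$, this neighbourhood contains some $g\in\Lambda_i$. Then $g\in A_i$, and so $\hat\varphi(x_i)\in\varphi(A_i)$. It remains to apply $\hat\varphi$ to \eqref{relation}.
\end{proof}

\section{Proof of the main theorem}\label{Section4}

In this section, we first extend Theorem \ref{product} from finite quotients to all finite-dimensional unitary representations. We then construct the group $H$ and establish the spectral gap.

\subsection{The results of Corlette and Gromov--Schoen}

\begin{thm}[Corlette, Gromov--Schoen]\label{superrigid}
Let $\Gamma'$ be a lattice in $\cG$, let $k$ be a local field of characteristic zero, and let $L$ be a connected adjoint absolutely simple $k$-group. Let $\psi\colon\Gamma'\to L(k)$ be a homomorphism with Zariski dense and unbounded image. Then $k$ is archimedean, and $\psi$ agrees on a subgroup of finite index with a continuous homomorphism $\cG\to L(k)$.
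\end{thm}

\begin{proof}
See \cite{Co92} for archimedean $k$ and \cite{GS92} for non-archimedean $k$.
\end{proof}

Put $\bG=\Res_{F/\QQ}G$ and $\bG_i=\Res_{F/\QQ}G_i$. These groups are almost $\QQ$-simple and their real points are non-compact. Their arithmetic subgroups are therefore Zariski dense \cite[Theorem 1]{Bo66}. The next statement is a well-known consequence of Theorem \ref{superrigid}, and we include the deduction.

\begin{cor}\label{decomposition}
Let $\pi\colon\Gamma_0\to\mathrm U(N)$ be a homomorphism. There are a rational representation $\rho\colon\bG_\CC\to\GL_{N}$ and a homomorphism $\varphi\colon\Gamma_0\to\GL_N(\CC)$ with finite image such that $\pi(\gamma)=\varphi(\gamma)\rho(\gamma)$ for all $\gamma\in\Gamma_0$.
\end{cor}

\begin{proof}
Choose $\Gamma'\subset\Gamma_0$ of finite index such that the Zariski closure $\mathbf M$ of $\pi(\Gamma')$ in $\GL_N(\CC)$ is connected. It is reductive because $\pi$ is unitary, and then semisimple because $\Gamma'$ has finite abelianization. Let $L$ be a simple factor of the adjoint group of $\mathbf M$, with its split $\QQ$-structure, and let $\psi\colon\Gamma'\to L(\CC)$ be the induced homomorphism.

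The group $\psi(\Gamma')$ is infinite, finitely generated and relatively compact. By Schur's theorem it contains an element of infinite order. This element is semisimple, so in the adjoint representation it has an eigenvalue $\zeta$ which is not a root of unity. The field generated by $\zeta$ and the matrix entries of $\psi(\Gamma')$ is finitely generated. By \cite[Lemma 4.1]{Ti72}, it embeds in a local field $k$ in such a way that $|\zeta|\neq1$.

By Theorem \ref{superrigid}, we may take $k=\CC$. We extend the embedding to an automorphism $\varsigma$ of $\CC$. Then $\varsigma\circ\psi$ agrees, on a subgroup of finite index, with a continuous homomorphism $G(\RR)\to L(\CC)$. The latter is algebraic, since $G$ is simply connected. Applying $\varsigma^{-1}$, we see that $\psi$ agrees on a subgroup of finite index with a rational homomorphism $\bG_\CC\to L_\CC$.

As $\bG$ is simply connected, the product of these homomorphisms over all $L$ lifts to $\rho\colon\bG_\CC\to\mathbf M$. The centre of $\mathbf M$ is finite, so $\pi=\rho$ on a normal subgroup $\Gamma''\subset\Gamma_0$ of finite index. For $\gamma\in\Gamma_0$, the element $\varphi(\gamma)=\rho(\gamma)^{-1}\pi(\gamma)$ centralizes $\rho(\Gamma'')$. By Zariski density it centralizes the whole image of $\rho$. Hence $\varphi$ is a homomorphism, it is trivial on $\Gamma''$, and $\pi=\varphi\rho$.
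\end{proof}

\begin{prop}\label{unitary}
Let $A_1,A_2,A_3$ be as in Theorem \ref{product}. Let $\pi\colon\Gamma\to\mathrm U(N)$ be a homomorphism, and let $\cA_i$ be the closure of $\pi(A_i)$ in $\mathrm U(N)$. Then
$$
\pi(c)\in\cA_1\cA_2\cA_1\cA_3 .
$$
\end{prop}

\begin{proof}
Write $\pi=\varphi\rho$ on $\Gamma_0$, as in Corollary \ref{decomposition}. A compact subgroup of $\GL_N(\CC)$ is cut out by real polynomial equations. So the set of $g\in\bG_i(\RR)$ with $\rho(g)\in\cA_i$ is Zariski closed. It contains the arithmetic subgroup $A_i\cap\ker\varphi$, and is therefore all of $\bG_i(\RR)$. Thus $\rho(\Gamma_i)\subset\cA_i$, and it follows that $\varphi(A_i)\subset\cA_i$. Since $c\in\Gamma_3$, Theorem \ref{product} now gives
$$
\pi(c)=\varphi(c)\rho(c)\in\varphi(A_1)\varphi(A_2)\varphi(A_1)\varphi(A_3)\rho(\Gamma_3)\subset\cA_1\cA_2\cA_1\cA_3 ,
$$
as required.
\end{proof}

\subsection{A free product in $\Gamma$}

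\begin{prop}\label{pingpong}
There are elements $u_0,\dots,u_m\in\Gamma$ of infinite order and a finite set $\Sigma\subset\Gamma_0\setminus\{1\}$ with the following properties.

(a) The elements $c,u_0,\dots,u_m$ generate $\Gamma$.

(b) If $A_i\subset\Gamma_i$ are subgroups disjoint from $\Sigma$, then the natural map
$$
A_1*A_2*A_3*\langle u_0\rangle*\cdots*\langle u_m\rangle\longrightarrow\Gamma
$$
is injective.
\end{prop}

\begin{proof}
We use the following observation twice. Let $O^+,O^-$ be disjoint subsets of $\partial X$ with union $O$, and suppose that $u(\partial X\setminus O^-)\subset O^+$. Then $u^{-1}(\partial X\setminus O^+)\subset O^-$, and hence
\begin{equation}\label{pong}
u^k(\partial X\setminus O)\subset O\qquad\text{for all }k\neq0 .
\end{equation}

By Proposition \ref{subgroups}, the compact sets $\partial X_1,\partial X_2,\partial X_3$ are pairwise disjoint. Let $\mathcal L$ be their union. It is a proper subset of the connected space $\partial X$. Choose a loxodromic $u_0\in\Gamma$ with both fixed points outside $\mathcal L$. Choose disjoint open neighbourhoods $O_0^\pm$ of $u_0^\pm$ whose closures avoid $\mathcal L$. After replacing $u_0$ by a power, \eqref{pong} holds for $u_0$ and $O_0=O_0^+\cup O_0^-$.

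The points $c^ku_0^+$, for $k\geq1$, are distinct. They lie outside $\partial X_3$, which is $c$-invariant, and they converge to $c^+\in\partial X_3$. For large $k$ they therefore lie outside $\mathcal L\cup\overline{O_0}$. Note that $c^ku_0^+$ is the attracting point of $c^ku_0c^{-k}$ and the repelling point of its inverse.

Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$. By the previous paragraph there are loxodromic elements $f_j,g_j\in\langle c,u_0\rangle$, for $1\leq j\leq m$, such that the $2m$ points $f_j^+$, $g_j^-$ are distinct and lie outside $\mathcal L\cup\overline{O_0}$. Choose open neighbourhoods $O_j^+$ of $f_j^+$ and $O_j^-$ of $g_j^-$ whose closures are pairwise disjoint and avoid $\mathcal L\cup\overline{O_0}$. Since $c$ and $u_0$ have no common fixed point, there is $w_j\in\{1,c,u_0\}$ with $w_j\gamma_jg_j^+\neq f_j^-$. For a large integer $k$, put
$$
u_j=f_j^k\,w_j\gamma_j\,g_j^k .
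$$
The element $g_j^k$ maps $\partial X\setminus O_j^-$ into a small neighbourhood of $g_j^+$. The element $w_j\gamma_j$ maps this into a fixed compact set not containing $f_j^-$, which $f_j^k$ maps into $O_j^+$. So \eqref{pong} holds for $u_j$ and $O_j=O_j^+\cup O_j^-$. The group $\langle c,u_0,u_j\rangle$ contains $\gamma_j$, which proves (a).

Next choose open neighbourhoods $N_i$ of $\partial X_i$, for $i=1,2,3$, which are disjoint from one another and from $O_0,\dots,O_m$. The set $\partial X\setminus N_i$ is a compact subset of $\partial X\setminus\partial X_i$. By proper discontinuity, all but finitely many $\gamma\in\Gamma_i$ satisfy
\begin{equation}\label{ping}
\gamma(\partial X\setminus N_i)\subset N_i .
\end{equation}
Let $\Sigma$ be the set of non-trivial exceptions, for $i=1,2,3$.

As $\partial X$ is connected, some point $\omega\in\partial X$ lies in none of the disjoint open sets $N_i$ and $O_j$. By \eqref{pong}, \eqref{ping} and induction on the length, every non-empty reduced word in the $A_i$ and the $u_j$ moves $\omega$ into one of these sets. This proves (b), and shows that each $u_j$ has infinite order.
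\end{proof}

\subsection{The spectral gap}

\begin{thm}\label{mainthm}
Let $\Gamma$ be a lattice in $\Sp(n,1)$ with $n\geq4$, or in $\Ffour$. There are a finite set $S\subset\Gamma$ and a constant $\varepsilon>0$ with the following properties.

(a) The group $H=\langle S\rangle$ is Zariski dense and has infinite index in $\Gamma$. It is the free product of a non-trivial free group and three lattices in $\Sp(2,1)$.

(b) For every finite-dimensional unitary representation $\pi$ of $\Gamma$ and every vector $v$,
$$
\sum_{s\in S}\|\pi(s)v-v\|^2\geq \varepsilon\,\|v-P_\Gamma v\|^2 .
$$

(c) The group $H$ is transitive on every finite transitive $\Gamma$-set $Y$, and
$$
\sum_{s\in S}|sZ\,\triangle\, Z|\geq \frac{\varepsilon}{2}\,|Z|\qquad\text{for all } Z\subset Y \text{ with } |Z|\leq |Y|/2 .
$$
In particular $H$ maps onto every finite quotient of $\Gamma$, and the Cayley graphs of these quotients with respect to $S$ form a family of expanders.
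\end{thm}

\begin{proof}
Take $u_0,\dots,u_m$ and $\Sigma$ from Proposition \ref{pingpong}, and then take $A_1,A_2,A_3$ from Theorem \ref{product} for this $\Sigma$. Let $S$ consist of $u_0,\dots,u_m$ together with a finite generating set of each $A_i$. We prove (b) and (c) first.

(b) Put $\delta=\max_{s\in S}\|\pi(s)v-v\|$. By \eqref{kazhdan}, there is a constant $C\geq1$, independent of $\pi$ and $v$, such that
$$
\|v-P_{A_i}v\|\leq C\delta\qquad\text{for }i=1,2,3 .
$$
The vector $P_{A_i}v$ is fixed by the closure $\cA_i$ of $\pi(A_i)$. So every element of $\cA_i$ moves $v$ by at most $2C\delta$. By Proposition \ref{unitary}, the operator $\pi(c)$ is a product of four such elements, and hence
$$
\|\pi(c)v-v\|\leq 8C\delta .
$$
The set $S\cup\{c\}$ generates $\Gamma$ by Proposition \ref{pingpong}(a). If $C'$ is the constant in \eqref{kazhdan} for this generating set, then $\|v-P_\Gamma v\|\leq 8CC'\delta$. This gives (b) with $\varepsilon=(8CC')^{-2}$.

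(c) Applying (b) to the indicator function of a subset $Z$ in $\ell^2(Y)$, we find
$$
\sum_{s\in S}|sZ\,\triangle\,Z|\geq\varepsilon\,|Z|\Big(1-\frac{|Z|}{|Y|}\Big).
$$
This implies the stated inequality. If $Z$ is an orbit of $H$, then the left side vanishes, so $Z=Y$. The last assertion is the case where $Y$ is a finite quotient group of $\Gamma$.

(a) The free product decomposition is Proposition \ref{pingpong}(b). It shows that $H$ maps onto $\ZZ$. Subgroups of finite index in $\Gamma$ have finite abelianization, so $H$ has infinite index. By (c), the group $H$ is dense in $\widehat\Gamma$. Hence $H\cap\Gamma_0$ and $\Gamma_0$ have the same closure in $G(F_\fp)$, and so they have the same Zariski closure, which is $G$.
\end{proof}

\begin{cor}\label{lastcor}
The representation $\ell^2(\Gamma/H)$ is not weakly contained in the family of finite-dimensional unitary representations of $\Gamma$. In particular, no non-uniform lattice in $\cG$ has property FD.
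\end{cor}

\begin{proof}
Choose $g\in\Gamma\setminus H$, and consider the self-adjoint element
$$
\Theta=\sum_{s\in S}(1-s)^*(1-s)-\frac{\varepsilon}{4}\,(1-g)^*(1-g)
$$
of the group algebra $\CC[\Gamma]$. In any unitary representation we have $\|\pi(g)v-v\|\leq2\|v-P_\Gamma v\|$. By Theorem \ref{mainthm}(b), the element $\Theta$ therefore acts as a positive operator in every finite-dimensional unitary representation. The same then holds in every representation weakly contained in this family. However, if $v\in\ell^2(\Gamma/H)$ is the indicator function of the trivial coset, then $\langle\Theta v,v\rangle=-\varepsilon/2<0$.

Property FD would imply that every unitary representation of $\Gamma$ is weakly contained in the family of those with finite image, and the irreducible ones among these are finite-dimensional. So $\Gamma$ does not have property FD.
\end{proof}

\end{document}
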